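# Exponential entropy decay, uniformly in the number of particles, for hard-sphere and polyatomic gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the relative entropy of Kac's $N$-particle system decays exponentially, with constants independent of $N$ and of the symmetric initial law. This holds for hard spheres, for all cutoff hard potentials, and for the polyatomic kernels of Gamba and Pavić-Čolić. The same estimate holds for the homogeneous Boltzmann equation. We also prove that Cercignani's linear entropy production inequality holds under one exponential moment of order $2-\gamma$, without smoothness or lower bounds, and that this order is optimal.

## 1. Model and results

### 1.1 The model

Fix $\kappa\ge 3/2$.

- In the polyatomic case, $\kappa=\alpha+5/2$ with $\alpha>-1$. A molecule is $z=(v,I)\in Z=\mathbb R^3\times(0,\infty)$, and $dz=dv\,I^\alpha dI/\Gamma(\alpha+1)$.
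- In the monatomic case, $\kappa=3/2$, $Z=\mathbb R^3$, $I\equiv0$ and $dz=dv$.

The letter $e$ always denotes the energy $e=|v|^2/2+I$. The Maxwellian is $M=(2\pi)^{-3/2}\exp(-e)$.

A probability measure on $Z$ has a mean velocity $U$ and a temperature $T$, where $\kappa T$ is the mean of $|v-U|^2/2+I$. It is *normalized* if $U=0$ and $T=1$. To normalize it means to apply $z\mapsto((v-U)/\sqrt T,\,I/T)$.

A collision of $(z,z_*)$ preserves $y=(v+v_*,e+e_*)$, and hence $E=|v-v_*|^2/4+I+I_*$. Given $y$, the pair is determined by its *shape* $\omega=(\vartheta,\mathsf R,\mathsf r)\in S^2\times[0,1]^2$:
$$v-v_*=2\sqrt{\mathsf RE}\,\vartheta,\qquad I=\mathsf r(1-\mathsf R)E,\qquad I_*=(1-\mathsf r)(1-\mathsf R)E .$$
We have $dz\,dz_*=cE^{2\kappa-5/2}dy\,\pi(d\omega)$, where $\pi$ is the probability measure proportional to $\mathsf R^{1/2}(1-\mathsf R)^{2\alpha+1}(\mathsf r(1-\mathsf r))^\alpha d\vartheta\,d\mathsf R\,d\mathsf r$. In the monatomic case $\mathsf R=1$ and $\pi$ is uniform on $S^2$. Primes refer to the pair with the same $y$ and shape $\omega'$, and $d\pi'=\pi(d\omega')$.

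The collision kernel $B(y,\omega,\omega')$ is symmetric in $(\omega,\omega')$ and invariant under exchange of the two molecules. We assume that, for some $\gamma\in[0,2]$,
$$B\ge E^{\gamma/2}\beta(\omega,\omega'),\qquad \int B\,d\pi'\le C_BE^{\gamma/2}.\tag{B}$$
Here $\beta$ is symmetric, $0\le\beta\le1$, and $\int\beta\,d\pi'\ge\nu_0>0$. It is also irreducible: if $u\in L^2(\pi)$ and $\beta\,(u-u')=0$ a.e., then $u$ is constant.

Hypothesis (B) covers the monatomic kernels $|v-v_*|^\gamma b(\vartheta\cdot\vartheta')$ with $0\ne b\in L^1$, including hard spheres. It also covers every kernel in [GP, Assumption 3.1] whose lower bound is not a.e. zero. Indeed, such a kernel is at least $E^{\gamma/2}\beta_0(\vartheta\cdot\vartheta',\mathsf R',\mathsf r')$ with $0\le\beta_0\le1$ and $\beta_0\not\equiv0$. Take for $\beta$ the maximum of $\beta_0$ and its transpose. If $\beta\,(u-u')=0$, then $u$ depends only on $\vartheta$ and is fixed by convolution with a zonal probability density. By the Funk–Hecke formula it is constant.

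**The Boltzmann equation** is
$$\partial_tf=Q(f,f)=\iint B\,(f'f'_*-ff_*)\,d\pi'dz_* .$$
Put $J(a,b)=(a-b)\log(a/b)$ and
$$H(f)=\int f\log\frac fM\,dz,\qquad D(f)=\frac14\int B\,J(ff_*,f'f'_*)\,d\pi'dz\,dz_* .$$

A *solution* is a family of normalized densities solving the equation in $L^1((1+e)dz)$, continuous for $t\ge0$ and $C^1$ for $t>0$. We require that $\int e^{1+\gamma/2}f_t$ be locally bounded on $[0,\infty)$, and that all moments be locally bounded on $(0,\infty)$. The solutions of [GP, Theorems 6.3 and 7.1] have these properties. For the monatomic case see [MW]. Our constants do not depend on these moment bounds.

**Kac's system** lives on $\Sigma_N=\{\sum v_i=0,\ \sum e_i=N\kappa\}\subset Z^N$. Its equilibrium $\sigma_N$ is $M^{\otimes N}$ conditioned on $\Sigma_N$. Its generator is
$$\mathcal L_NF=\frac1N\sum_{i<j}\int B_{ij}\,(F'_{ij}-F)\,d\pi',$$
where $F'_{ij}$ is $F$ evaluated after the pair $(i,j)$ receives the shape $\omega'$. The semigroup $P_t=\exp(t\mathcal L_N)$ is reversible for $\sigma_N$. For a probability density $F$, put $\operatorname{Ent}F=\int F\log F\,d\sigma_N$. *Symmetric* means invariant under permutations of the particles.

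### 1.2 Results

**Theorem 1.** Assume (B) with $\gamma\in(0,2]$. There is $\lambda=\lambda(\kappa,B)>0$ such that, for all $N\ge2$, all symmetric probability densities $F$ and all $t\ge0$,
$$\operatorname{Ent}(P_tF)\le2\exp(-\lambda t)\operatorname{Ent}F .$$

In particular, if $\operatorname{Ent}F=O(N)$, the whole $N$-particle law reaches equilibrium in total variation in time $O(\log N)$.

**Theorem 2.** Assume (B) with $\gamma\in(0,2]$. There is $\lambda=\lambda(\kappa,B)>0$ such that every solution of the Boltzmann equation satisfies
$$H(f_t)\le2\exp(-\lambda t)H(f_0).$$

**Theorem 3.** Assume (B) with $\gamma\in[0,2]$, and let $\theta\in(0,1]$. If $\theta\ge1-\gamma/2$, then for all $a,A>0$ there is $\lambda>0$ such that
$$D(f)\ge\lambda H(f)\quad\text{for every normalized } f \text{ with }\int\exp(ae^\theta)f\,dz\le A .$$
If $\theta<1-\gamma/2$, this statement is false.

**Corollary 4.** Let $\gamma\in[1,2]$, and let $B$ be one of the monatomic or polyatomic kernels listed after (B). For every solution and every $t_0>0$ there is $\lambda>0$ such that $D(f_t)\ge\lambda H(f_t)$ for all $t\ge t_0$.

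The proofs use compactness, so the constants are not explicit.

### 1.3 Previous results

*Polyatomic gases.* Gamba and Pavić-Čolić [GP] proved well-posedness and moment bounds. Alonso and Čolić developed the integrability and regularity theory [AC]. Rates of convergence were obtained near equilibrium [DL], and for large oscillations with small relative entropy [KS]. I know of no earlier rate for general data.

*Cercignani's conjecture* [Ce] is the inequality $D\ge\lambda H$. It fails for $\gamma<2$, even under bounds on all polynomial moments and Sobolev norms [BC]. Villani [V] proved it for kernels bounded below by $1+|v-v_*|^2$. For physical kernels he proved $D\ge\lambda_\varepsilon H^{1+\varepsilon}$ under smoothness, moment and lower bounds. Exponential convergence in $L^1$ for monatomic hard potentials was obtained by spectral methods [Mo, LM].

Corollary 4 establishes, away from $t=0$, what [DMV] calls the strong semigroup Cercignani conjecture. To my recollection, [DMV] also suggests that exponential moments may restore the inequality. For an analogous result on the Becker–Döring equations see [CEL].

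*Kac's program* [K] seeks to derive relaxation from estimates uniform in $N$. A uniform spectral gap was proved by Janvresse [J] for Kac's walk, and by Carlen, Carvalho and Loss [CCL2] for hard spheres. For typical chaotic data, a gap gives only a relaxation time $O(N)$. This motivates the problem of uniform exponential entropy decay; see [CCL1, §5].

Villani [V] solved that problem for the one-dimensional model with rates $1+v_i^2+v_j^2$. For Kac's walk itself, the entropy production constant is exactly $2/(N-1)$ [V, Ei, GWX]. Mischler and Mouhot [MM] obtained uniform but non-exponential relaxation for chaotic data, and [CCE] proves inequalities for restricted classes of densities. As noted in [BGLR], small entropy production does not exclude exponential decay. Theorem 1 proves this decay for the physical models.

### 1.4 Method

The main step is a Cercignani inequality for *correlated* pairs, with an error measured by mutual information (Proposition 9). We apply it while revealing the $N$ particles one at a time, and the errors telescope. The remaining error is the energy carried by very fast particles, which a Povzner estimate controls after integration in time.

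The chain rule argument is in the spirit of [LY] and [CRW]. Telescoping of mutual information is the idea behind correlation rounding [RT]. Lemma 13 uses the conjugate process of [CCL2].

## 2. Two-particle estimates

Write $dM=M\,dz$ and $dM^2=dM\otimes dM$. The symbol $\|\cdot\|$ denotes the $L^2$ norm for the relevant equilibrium measure. Let $\Pi$ be conditional expectation given $y$ under $dM^2$, that is, averaging over $\pi$. The density of $y$ is the bounded function $p_2=cE^{2\kappa-5/2}\exp(-e-e_*)$. Put
$$W_\theta=\min(E,E^{1-\theta}),\qquad W=W_1=\min(E,1),\qquad\tau_s(f)=\int_{e>s}ef\,dz .$$

Let $\Psi(a,b)=a\log(a/b)-a+b$ and $[x]=|x|1_{|x|>1}$. We use the following elementary inequalities:
$$(\sqrt a-\sqrt b)^2\le\Psi(a,b)\le J(a,b),\qquad a[\log(a/b)]\le3\Psi(a,b),\tag{1}$$
$$a1_{a>4}+a[\log_-a]\le C(\sqrt a-1)^2,\qquad\Psi(a,1)\le C_K(\sqrt a-1)^2\ \text{ for }a\le K,\tag{2}$$
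$$ax\le\Psi(a,b)+b(\exp x-1).\tag{3}$$
Also $\|\sqrt G-1\|^2\le2\operatorname{Var}\sqrt G$ for every probability density $G$.

**Lemma 5.** If $G\ge0$ has $\pi$-mean $\bar G$, then $\int\Psi(G,\bar G)\,d\pi\le C\iint\beta J(G,G')\,d\pi\,d\pi'$.

*Proof.* Take $\bar G=1$. The operator of the form $\frac12\iint\beta(u-u')^2$ is multiplication by a function at least $\nu_0$, minus a Hilbert–Schmidt operator. Its null space consists of the constants, so it has a spectral gap. By (1) and (2), this controls the integral over $\{G\le K^2\}$, where $K=2/\nu_0$.

Markov's inequality gives $\int\beta1_{G'\le K}\,d\pi'\ge\nu_0/2$. If $G>K^2$ and $G'\le K$, then $J(G,G')\ge\frac14G\log G$. This controls the rest. ∎

Call a probability measure on $Z$ *$R$-regular* if the mean of $e^3$ is at most $R$ and the temperature is at least $1/R$.

**Lemma 6.**

(a) As $x\to0$, the probability $\pi(\min(e,e_*)\le xE)$ tends to $0$, uniformly in $y$.

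(b) We have $e\le4E+2e_*$. There is $c_0\in(0,1)$ such that $e_*\le e/4$ implies
$$E\ge e/8\qquad\text{and}\qquad\int\beta\,1_{\{e',e'_*\ge c_0e\}}\,d\pi'\ge\nu_0/2 .$$

(c) There is $c=c(R)>0$ such that, for every $z$, every $R$-regular measure gives mass at least $c$ to $\{z_*:E(z,z_*)\ge c,\ e_*\le1/c\}$.

*Proof.* The event in (a) confines $\sqrt{\mathsf R}\,\vartheta$ to two balls of radius $\sqrt{2x}$. The law of this vector is compactly supported and has no atoms, which proves (a). Part (b) follows from $|v|^2\le2|v-v_*|^2+2|v_*|^2$ and (a).

For (c), take independent samples $z_1,z_2$. Then $E(z_1,z_2)$ has mean at least $1/R$ and bounded second moment. By the Paley–Zygmund inequality, it exceeds $1/(2R)$ with probability bounded below. Now use $E(z_1,z_2)\le2E(z,z_1)+2E(z,z_2)$, and Markov's inequality for $e_*$. ∎

**Lemma 7.** For $\varphi,\chi\in L^2(dM)$,
$$\|p_2\,\Pi(\varphi\otimes\chi)\|_{L^{5/2}(dy)}\le C\|\varphi\|\,\|\chi\|.\tag{4}$$
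For fixed $\chi$, the map $\varphi\mapsto W\,\Pi(\varphi\otimes\chi)$ is compact from $L^2(dM)$ to $L^2(dM^2)$.

*Proof.* Strichartz's inequality [S] states that
$$\Big\|\int\exp\big(i(x\cdot v+t|v|^2/2)\big)a(v)\,dv\Big\|_{L^{10/3}(\mathbb R^4)}\le C\|a\|_{L^2(\mathbb R^3)}.$$
Put $\tilde\varphi(x,t)=\int\exp(i(x\cdot v+te))\varphi\,dM$. Minkowski's and Cauchy–Schwarz's inequalities in $I$ give $\|\tilde\varphi\|_{10/3}\le C\|\varphi\|$. Also $\|\tilde\varphi\|_\infty\le\|\varphi\|$. The Fourier transform of $p_2\Pi(\varphi\otimes\chi)$ is $\tilde\varphi\tilde\chi\in L^{5/3}$, so Hausdorff–Young gives (4).

For compactness we may assume that $\chi$ is supported in $\{e\le K\}$. Let $\varphi_n\rightharpoonup0$. Then $|\tilde\varphi_n|^2$ is bounded in $L^2(\mathbb R^4)$ and tends to $0$ pointwise, hence weakly. Since $|\tilde\chi|^2\in L^2$, Plancherel's theorem gives $p_2\Pi(\varphi_n\otimes\chi)\to0$ in $L^2(dy)$.

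On the part of the support where $\varepsilon\le E\le1/\varepsilon$, the function $p_2$ is bounded below, by Lemma 6(b). Where $E<\varepsilon$, we have $W<\varepsilon$. Where $E>1/\varepsilon$, use
$$|\Pi(\varphi_n\otimes\chi)|^2\le\Pi(\varphi_n^2\otimes\chi^2)\,\Pi(1_{e_*\le K})$$
and Lemma 6(a). Let $n\to\infty$, then $\varepsilon\to0$. ∎

We use two classical facts; see [CIP, Ch. 3], [BDLP] and [GP, §2]. First, a normalized density $f$ for which $ff_*$ depends only on $y$ equals $M$. Second, if $\varphi\in L^2(dM)$ and $\varphi+\varphi_*$ depends only on $y$, then $\varphi\in\operatorname{span}(1,v,e)$.

**Lemma 8.** Let $\mathcal Q(V)=\int W(V-\Pi V)^2dM^2$. If $u\ge0$ and $u^2M$ is a normalized, $R$-regular probability density, then
$$\|u-1\|^2\le C_R\,\mathcal Q(u\otimes u).$$

*Proof.* Otherwise there are such $u_n\neq1$ with $\mathcal Q(V_n)=o(\|u_n-1\|^2)$, where $V_n=u_n\otimes u_n$. Pass to a subsequence with $u_n\rightharpoonup u\ge0$.

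*Step 1: $u\ne0$.* By Lemma 6(c), there is a set $\mathcal C=\{E\ge c,\ e+e_*\le1/c\}$ with $\int_{\mathcal C}V_n^2\,dM^2\ge c$ for all $n$. If $u=0$, then $\Pi V_n\to0$ in $L^1$. By (4), $\Pi V_n$ is bounded in $L^{5/2}(\mathcal C)$, so it tends to $0$ in $L^2(\mathcal C)$. This contradicts $\mathcal Q(V_n)\to0$.

*Step 2: $u_n\to1$ strongly.* Put $w_n=u_n-u$ and test $W(V_n-\Pi V_n)$ against $w_n\otimes u$. The term containing $\Pi$ tends to $0$ by Lemma 7. Therefore
$$\int u_nw_n\nu_n\,dM\to0,\qquad\text{where }\nu_n(z)=\int W\,u_n(z_*)u(z_*)\,dM_* .$$
The $\nu_n$ are uniformly bounded and uniformly Lipschitz. They converge locally uniformly to $\nu=\int Wu_*^2\,dM_*$, which is positive and continuous on $\bar Z$. The measures $u_n^2\,dM$ are tight. Hence $\int\nu w_n^2\,dM\to0$, and then $\|w_n\|\to0$.

By the moment bound, $u^2M$ is normalized. Since $\mathcal Q(u\otimes u)=0$, we get $u=1$.

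*Step 3: linearization.* Put $\varphi_n=w_n/\|w_n\|$. Since $\|w_n\otimes w_n\|=\|w_n\|^2$, the functions $S_n=\varphi_n\otimes1+1\otimes\varphi_n$ satisfy $\mathcal Q(S_n)\to0$. So every weak limit of $\varphi_n$ lies in $\operatorname{span}(1,v,e)$. For $\chi$ in this span, normalization and Hölder's inequality give
$$2\int\chi w_n\,dM=-\int\chi w_n^2\,dM=O(\|w_n\|^{4/3}).$$
Hence $\varphi_n\rightharpoonup0$.

Test $W(S_n-\Pi S_n)$ against $\varphi_n\otimes1$. By Lemma 7 and $\varphi_n\otimes\varphi_n\rightharpoonup0$, we obtain $\int W\varphi_n(z)^2\,dM^2\to0$. This is impossible, because $\inf_z\int W\,dM_*>0$. ∎

## 3. A Cercignani inequality for correlated pairs

Let $g$ be a symmetric probability density on $Z^2$ with marginal $f$, and put $G=g/(MM_*)$. Define
$$\mathcal D_\theta(g)=\int W_\theta\,\beta\,J(G,G')\,d\pi'dM^2,\qquad\mathcal I(g)=\int g\log\frac g{ff_*}.$$

**Proposition 9.** Fix $\theta\in(0,1]$, $a,b,A>0$ and $R\ge1$. There is $C$ such that the following holds for every $s\ge1$. Suppose $f$ is normalized, with
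$$\int e^3f\le R,\qquad\int\exp\big(a(e\wedge s)^\theta\big)f\le A .$$
Let $\mathcal N$ be the set of $z$ for which the conditional law $g(\cdot\,|z)$ is not $R$-regular. Then
$$H(f)\le C\big(\mathcal D_\theta(g)+\exp(bs)\,\mathcal I(g)\big)+18\,\tau_s(f)+\int_{\mathcal N}f\log_+\frac fM .$$

It will be important that the last two coefficients are absolute.

*Proof.* Put $X=\mathcal D_\theta(g)+\exp(bs)\mathcal I(g)$ and
$$h=\frac fM,\quad u=\sqrt h,\quad\psi=1_{h>4}\log h,\quad\bar G=\Pi G,\quad d=\log\frac G{\bar G},\quad i=\log\frac G{hh_*}.$$

**Step 1: moderate values of $h$.** Lemma 5 gives $\int W\Psi(G,\bar G)\,dM^2\le CX$. By (1), $\|\sqrt G-u\otimes u\|^2\le X$. Hence
$$\mathcal Q(u\otimes u)\le\int W\big(u\otimes u-\sqrt{\bar G}\big)^2dM^2\le CX,$$
and Lemma 8 gives $\|u-1\|^2\le CX$. By Jensen's inequality, $\|\sqrt{\bar G}-1\|^2\le\|\sqrt G-1\|^2\le CX$.

Put $m=\int_{h>4}f$ and $\bar m=\int_{\bar G>4}\bar G\,dM^2$. Then (1) and (2) yield
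$$m+\bar m+\int\big([i]+W[d]+[\log_-h_*]\big)g\le CX,\qquad H(f)\le CX+\int\psi f .\tag{5}$$

**Step 2: very large values of $h$.** We claim that
$$\int_{\mathcal N^c}(\psi-6e)_+f\le CX.\tag{6}$$
Let $Y=uu_*(p_2\bar G)^{3/5}1_{\{h>4,\ \bar G>4\}}$. By (4) and Hölder's inequality,
$$\int Y\,dM^2\le Cm^{1/2}\bar m^{3/5}\le CX,$$
where we used $\bar m\le1$. Where $Y$ and $G$ are positive,
$$\frac YG\ge\log\frac YG=\frac1{10}\log G-\frac i2-\frac{3d}5+\frac35\log p_2 .$$
Where $\bar G\le4$, we have $\log G\le|d|+\log4$.

Let $\mathcal P=\{E\ge c,\ e_*\le1/c\}$, with $c$ from Lemma 6(c). On $\mathcal P$ we have $-\log p_2\le e+C$. Since $\log h=\log G-i-\log h_*$, we get
$$(\psi-6e)_+\le C+6|i|+6|d|+\log_-h_*+10\,Y/G\qquad\text{on }\mathcal P\cap\{h>4\}.$$
Integrate against $g$ over this set. The right side contributes at most $CX$, by (5). For $z\notin\mathcal N$, the event $\mathcal P$ has conditional probability at least $c$. This proves (6).

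**Step 3: high energies.** Put $\xi=\min(\psi,e,s)$ and $\Lambda=\int\xi f<\infty$. We claim that
$$\Lambda\le CX+2\tau_s(f).\tag{7}$$
Let $a_1=\frac12\min(ac_0^\theta,b)$, and let $K\ge8$ be a large constant with $a_1K^\theta>1$. The region $e\le K$ contributes at most $Km$ to $\Lambda$. The region $e>s$ contributes at most $\tau_s(f)$. It remains to bound $\int_{K<e\le s}\xi g$.

Consider first the part where $e_*>e/4$. Splitting according to whether $i>1$, we bound it by
$$s\int_{i>1}g+3\Lambda\int_{e>K/4}f\le CX+12\kappa\Lambda/K .$$

By Lemma 6(b), the part where $e_*\le e/4$ is at most $(2/\nu_0)\int_\Omega\xi G\,d\rho$, where
$$d\rho=\beta\,d\pi'dM^2,\qquad\Omega=\{h>4,\ K<e\le s,\ e_*\le e/4,\ e',e'_*\ge c_0e\}.$$
The measure $\rho$ is invariant under $\omega\leftrightarrow\omega'$. Put $\ell=\log(G/G')$. On $\Omega$ we have $W_\theta\ge e^{1-\theta}/8$, so (1) gives
$$\int_{\Omega\cap\{\ell>1\}}e^{1-\theta}\ell\,G\,d\rho\le CX.\tag{8}$$

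Where $\ell>a_1e^\theta$, we have $\xi\le e\le e^{1-\theta}\ell/a_1$, and (8) applies.

On the rest of $\Omega$ we have
$$G\le G'\exp(a_1e^\theta).\tag{9}$$
There we use the identity
$$\log h=\ell-i-\log h_*+i'+\log h'+\log h'_* .$$
Both $e'\wedge s$ and $e'_*\wedge s$ are at least $c_0e$. So the identity implies
$$\xi\le\big(C+\ell1_{\ell>1}+[i]+[\log_-h_*]\big)+s1_{i'>1}+c_0^{-1}(\xi'+\xi'_*)1_{i'\le1}.$$
We integrate the three terms against $G\,d\rho$.

- The first contributes at most $CX$, by (5) and (8).
- By (9) and the invariance of $\rho$, the second contributes at most $3s\exp(bs/2)\,\mathcal I(g)\le CX$.
- Where $i'\le1$, inequality (9) and $e'_*\wedge s\ge c_0e>c_0K$ give
$$G\le3h'h'_*\exp\big(a(e'_*\wedge s)^\theta\big)\exp\big(-\tfrac a2(c_0K)^\theta\big).$$
The same bound holds with $e'$ in place of $e'_*$. So the third term contributes at most $CA\Lambda\exp(-\frac a2(c_0K)^\theta)$, with $C$ independent of $K$.

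For $K$ large, the coefficients of $\Lambda$ add up to at most $1/2$. This proves (7).

Finally, $\psi\le(\psi-6e)_++6\xi+6e1_{e>s}$. Use this on $\mathcal N^c$, and combine (5), (6) and (7). ∎

**Proof of Theorem 3.** Let $\theta\ge1-\gamma/2$ and $g=f\otimes f$. The moment assumption makes $f$ $R$-regular for some $R=R(a,A,\theta)$. Thus $\mathcal N$ is empty and $\mathcal I(g)=0$. Since $W_\theta\le E^{\gamma/2}$, we have $\mathcal D_\theta(g)\le4D(f)$. Let $s\to\infty$ in Proposition 9.

Now let $\theta<1-\gamma/2$. Take $f=M+q$ with $q=\exp(-2\max(K,e)^\theta)$, and let $K\to\infty$. Then
$$m:=\int q\asymp K^\kappa\exp(-2K^\theta),\qquad\int e^kq\le C_kmK^k .$$
The mass and temperature of $f$ tend to $1$. Its normalization $\hat f$ therefore has $\int\exp(e^\theta)\hat f$ bounded. The region $K/2\le e\le K$ gives $H(\hat f)=\int\Psi(\hat f,M)\ge cmK$.

Since $f'f'_*\ge MM_*$, we have $ff_*-f'f'_*\le qf_*+fq_*$. Since $f'f'_*\ge q'q'_*$, we have $\log(ff_*/f'f'_*)\le C(K+e+e_*)^\theta$. The upper bound in (B) is unaffected by the normalization, up to a constant. It gives $D(\hat f)\le CmK^{\theta+\gamma/2}$. Hence $D(\hat f)/H(\hat f)\to0$. ∎

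**Proof of Corollary 4.** By generation of exponential moments ([GP, Theorem 8.1(b)] and [ACGM]), there is $a>0$ with $\sup_{t\ge t_0}\int\exp(ae^{\gamma/2})f_t<\infty$. Apply Theorem 3 with $\theta=\gamma/2\ge1-\gamma/2$. ∎

## 4. Tails along the flow, and proof of Theorem 2

From now on $\gamma>0$. Put $a_0=c_0/6$.

**Lemma 10.** Let $f_t$ be a solution of the Boltzmann equation, or the one-particle marginal of $(P_tF)\sigma_N$ with $F$ symmetric. Let $\eta\in(0,1]$. Assume that $\eta=1$, or that $H(f_t)\le\eta$ for all $t$. For $S\ge8\kappa$ put $s=S+a_0^{-1}\log(1/\eta)$. Then for $t\ge1$,
$$\int e^3f_t\le R_0,\qquad\int\exp(a_0(e\wedge s))f_t\le C\exp(a_0S),\qquad\int_t^{t+1}\tau_s(f_r)\,dr\le CS^{-\gamma/2}\eta .$$
The constants $R_0$ and $C$ depend only on $\kappa$ and $B$.

*Proof.* Apply (3) with the test function $\frac e21_{e>x}$, or use $\tau_x\le\kappa$ if $\eta=1$. This gives
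$$\tau_x(f_t)\le C(\eta+\exp(-x/3)).\tag{10}$$
The second estimate follows by the layer-cake formula, since $a_0<1/3$ and $\eta\exp(a_0s)=\exp(a_0S)$.

Let $\phi$ be convex with $\phi(0)=\phi'(0)=0$, and put
$$\Delta(x_1,x_2)=\phi(x_1+x_2)-\phi(x_1)-\phi(x_2)=\int_0^{x_1}\!\!\int_0^{x_2}\phi''(r_1+r_2)\,dr_2\,dr_1 .$$
A collision changes $\phi(e)+\phi(e_*)$ by $\Delta(e,e_*)-\Delta(e',e'_*)$. For $e\ge e_*$, (B) and Lemma 6(b) bound the integral of this change against $B\,d\pi'$ by
$$Ce^{\gamma/2}\phi'(2e)\,e_*-ce^{\gamma/2}\Delta(c_0e,c_0e)1_{e_*\le e/4}.$$
Average over the partner, using $f_t$ for the Boltzmann equation and the empirical measure for Kac's system. Both have mean energy $\kappa$, so both give mass at least $1/2$ to $\{e_*\le e/4\}$ when $e\ge8\kappa$. Thus
$$\frac d{dt}\int\phi(e)f_t\le\int e^{\gamma/2}\big(C\phi'(2e)-c\Delta(c_0e,c_0e)1_{e\ge8\kappa}\big)f_t .\tag{11}$$

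For $\phi=x^3$, the moment $m_3=\int e^3f_t$ satisfies $m_3'\le C-cm_3^{1+\gamma/6}$. This gives the first estimate.

Now take $\phi''(x)=x^{-1-\gamma/2}1_{x>c_0s}$. Then $\phi'(x)\le Cs^{-\gamma/2}1_{x>c_0s}$, and $\Delta(c_0e,c_0e)\ge ce^{1-\gamma/2}$ for $e>s$. By (10), $\tau_{c_0s/2}(f_t)\le C\eta$. Therefore
$$0\le\int\phi(e)f_t\le Cs^{-\gamma/2}\eta,\qquad\frac d{dt}\int\phi(e)f_t\le Cs^{-\gamma/2}\eta-c\,\tau_s(f_t).$$
Integration in time gives the third estimate. ∎

For completeness we prove the integrated $H$-theorem in our class of solutions.

**Lemma 11.** Every solution satisfies $H(f_t)+\int_{t_0}^tD(f_r)\,dr\le H(f_{t_0})$ for $0\le t_0\le t$.

*Proof.* We may take $t_0=0$ and $H(f_0)<\infty$. Let $g$ solve the equation with kernel $B_j=B\wedge j$ and initial datum $f_0$. The operator $Q_j$ is bounded on $L^1((1+e)dz)$, so $g$ is global, nonnegative and conservative.

Let $h=g/M$, let $l_k$ be the logarithm truncated to $[-k,k]$, and let $\Phi_k(x)=\int_1^xl_k$. Then
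$$\frac d{dt}\int\Phi_k(h)\,dM=-\frac12\int B_j\,(gg_*-g'g'_*)_+\,\delta_k,\qquad\delta_k=l_k(h)+l_k(h_*)-l_k(h')-l_k(h'_*).$$
Where $gg_*>g'g'_*$, we have $-\delta_k\le3(|l_k(h)|+|l_k(h_*)|)$. This is clear if $\log h$ or $\log h_*$ is truncated. Otherwise use $l_k(h')+l_k(h'_*)\le\log_+(h'h'_*)\le\log_+(hh_*)$.

Since $h|l_k(h)|\le\Phi_k(h)+h+1$, Gronwall's lemma bounds $H(g_t)$ locally in time. Fatou's lemma, as $k\to\infty$, now gives the asserted inequality for $g$ and $B_j$.

Put $w=1+e$ and $\chi=w1_{f>g}$. Checking the possible signs of $f-g$ and $f_*-g_*$ gives
$$(ff_*-gg_*)(\chi'+\chi'_*-\chi-\chi_*)\le|f-g|f_*w_*+|f_*-g_*|fw .$$
By conservation, $n(t):=\int w|f-g|=2\int w(f-g)_+$. Hence
$$n'\le Cn\int w^{1+\gamma/2}f+2\int w\,|(Q-Q_j)(f,f)| .$$
So $n\to0$ locally uniformly as $j\to\infty$. Lower semicontinuity of $H$ and Fatou's lemma finish the proof. ∎

**Proof of Theorem 2.** Assume $0<H(f_0)<\infty$, and take $\eta=\min(1,H(f_0))$ in Lemma 10. Proposition 9, with $\theta=1$ and $g=f_t\otimes f_t$, gives
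$$H(f_t)\le C_SD(f_t)+18\tau_s(f_t)\qquad(t\ge1).$$
Integrate over $[1,1+k]$, with $k$ an integer, and use Lemma 11:
$$H(f_{1+k})\le\big(C_S/k+CS^{-\gamma/2}\big)H(f_0).$$
Choose $S$, and then $k$, so that the factor is at most $1/2$. Iteration gives the theorem. ∎

## 5. The equilibrium measure and systems of fixed size

Put $\kappa_n=n\kappa-3/2$. Under $M^{\otimes n}$, the following are independent:

- the Gaussian vector $\mathsf p=\sum v_i$;
- the Gamma$(\kappa_n)$ variable $X_n=\sum e_i-|\mathsf p|^2/(2n)$;
- the normalized configuration, whose law is $\sigma_n$.

Thus $(\sum v_i,\sum e_i)$ has density
$$p_n(\mathsf p,x)=(2\pi n)^{-3/2}\,\Gamma(\kappa_n)^{-1}\big(x-|\mathsf p|^2/(2n)\big)_+^{\kappa_n-1}\exp(-x).$$
Except when $n=2$ and the gas is monatomic, the one-particle marginal of $\sigma_n$ has density
$$\mu_n(z)=c_n\Big(n\kappa-e-\frac{|v|^2}{2(n-1)}\Big)_+^{(n-1)\kappa-5/2}.\tag{12}$$
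Under $\sigma_N$, given $N-n$ particles, the other $n$ have law $\sigma_n$ after normalization.

**Lemma 12.**

(a) For $n\ge4$ we have $\mu_n\le CM$. The marginal $f$ of a symmetric law $F\sigma_n$ satisfies $H(f)\le C(1+\operatorname{Ent}F)/n$.

(b) Let $n$ be large and $L,R\ge1$. If a probability density satisfies $f\le2\exp(L)\mu_n$ and $\int e^3f\le R$, then
$$\int f\log(f/\mu_n)\le2H(f)+CRLn^{-3/2}.$$

(c) The empirical temperature $T$ of $n\ge2$ given particles satisfies $\sigma_N(T<x)\le2(11x)^{\kappa_n}$.

*Proof.* (a) Stirling's formula gives $\sup p_n\le Cn^{-2}$ and $p_n(0,n\kappa)\ge cn^{-2}$ for $n\ge2$. The $j$-particle marginal of $\sigma_n$ is $M^{\otimes j}p_{n-j}(\cdot)/p_n(0,n\kappa)$. It is therefore at most $CM^{\otimes j}$ for $j\le n/2$. Superadditivity of entropy with $j=\lfloor n/2\rfloor$ gives $jH(f)\le\operatorname{Ent}F+C$.

(b) On $\{e\le\sqrt n\}$, formula (12) gives $\log(\mu_n/M)=b_n+O((1+e)^2/n)$ for a constant $b_n$. Both $\mu_n$ and $M$ give the complement mass $O(n^{-2})$, so $b_n=O(1/n)$. By (3),
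$$\Psi(f,\mu_n)\le2\Psi(f,M)+(M-\mu_n)^2/\mu_n .$$
The last term has integral $O(n^{-2})$ over $\{e\le\sqrt n\}$. On the complement, use $\Psi(f,\mu_n)\le2Lf+\mu_n$ and Markov's inequality.

(c) The ratio $X_n/X_N$ has the law of $nT/N$ and is independent of $X_N$. Also $\mathbb P(X_N\le2\kappa_N)\ge1/2$ and $n\kappa_N/N\le2\kappa_n$. Hence
$$\tfrac12\sigma_N(T<x)\le\mathbb P(X_n\le4\kappa_nx)\le\frac{(4\kappa_nx)^{\kappa_n}}{\Gamma(\kappa_n+1)}\le(11x)^{\kappa_n}.\qquad∎$$

For symmetric $F$ on $\Sigma_n$, put
$$\mathcal E_n(F)=\int W(E_{12})\,\beta\,J(F,F'_{12})\,d\pi'd\sigma_n .$$
If $F$ is bounded above and away from zero, then (B) gives
$$-\frac d{dt}\operatorname{Ent}(P_tF)\ge\frac N8\,\mathcal E_N(P_tF).\tag{13}$$

**Lemma 13.** For each $n\ge2$ there is $C_n$ such that $\operatorname{Ent}F\le C_n\mathcal E_n(F)$ for all symmetric probability densities $F$.

*Proof.* The case $n=2$ is Lemma 5. Let $n\ge3$. In this proof constants may depend on $n$.

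Let $T_k\le3/2$ be the temperature of the particles other than $k$. It is a polynomial in $z_k$. Let $\mathsf P_k$ be conditional expectation given $z_k$, and put $F_k=\mathsf P_kF$. By induction and $W(TE)\ge\min(T,1)W(E)$,
$$X:=\sum_k\int T_k\Psi(F,F_k)\,d\sigma_n\le C\mathcal E_n(F).$$
We show that $\operatorname{Ent}F\le CX$.

No two of the $T_k$ vanish together on the compact set $\bar\Sigma_n$. So for some $\varepsilon>0$, at most one of the indicators $w_k=w(z_k)=1_{T_k\ge\varepsilon}$ vanishes at any point. Define a self-adjoint contraction on $L^2(\mu_n)$ by
$$\mathsf K\varphi(x)=w(x)\,\mathbb E_{\sigma_n}[w(z_2)\varphi(z_2)\mid z_1=x].$$

*Step 1: $\mathsf K$ is compact, and maps $L^p$ to $L^2$ for some $p<2$.* We first show that $\mathsf K^2$ has a kernel with $\sup_x\|k(x,\cdot)\|_{L^q(\mu_n)}<\infty$ for some $q>1$.

On $\{w=1\}$, the density $\mu_n$ is bounded above and below. The law of $z_2$ given $z_1$ is an affine image of $\mu_{n-1}$, with temperature in $[\varepsilon,3/2]$. By (12), $\mu_{n-1}$ is bounded if $n\ge4$. In the polyatomic case, $\mu_2=c(2\kappa-|v|^2-I)_+^\alpha$ lies in $L^q(dz)$ for $q$ near $1$. In these cases $\mathsf K$ itself has such a kernel, and so does $\mathsf K^2$.

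In the monatomic case with $n=3$, given $v_1=x$, the velocity $v_2=v$ is uniform on the sphere $|x|^2+|v|^2+x\cdot v=9/2$. Its radius is bounded below when $w(x)=1$. The two-step density at $x'$ is therefore at most $C$ times the average over this sphere of
$$\delta\big(|x'|^2+|v|^2+x'\cdot v-9/2\big)=\delta\big((x'-x)\cdot v+|x'|^2-|x|^2\big).$$
The variable $(x'-x)\cdot v$ is uniform on an interval of length at least $c|x-x'|$. So $k(x,x')\le C/|x-x'|$, and $q=2$ works.

Thus $\mathsf K^2$ maps $L^1\to L^q$ and, by duality, $L^{q'}\to L^\infty$. By interpolation it maps $L^p\to L^{p'}$ with $1/p=1-1/(2q)$. Hence $\|\mathsf K\varphi\|_2\le C\|\varphi\|_p$. By Schur's test, $\mathsf K^2$ is a norm limit of the Hilbert–Schmidt operators with kernels $k\wedge j$. So $\mathsf K^2$, and hence $\mathsf K$, is compact.

*Step 2: a Poincaré inequality.* The operators $w_k\mathsf P_k$ are orthogonal projections. By Step 1, the product of any two distinct ones is compact. Their sum $\mathsf S$ therefore satisfies $\mathsf S\le1+(\mathsf S^2-\mathsf S)$, with $\mathsf S^2-\mathsf S$ compact. Since $\sum w_k\ge2$,
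$$\mathsf A:=\sum_kT_k(1-\mathsf P_k)\ge\varepsilon(2-\mathsf S)\ge\varepsilon-\text{compact}.$$
So $\mathsf A$ has a finite-dimensional null space and a gap above it.

A symmetric null vector has the form $\varphi(z_1)=\varphi(z_2)$. These $\varphi$ are the fixed points of the self-adjoint map $\varphi\mapsto\mathbb E[\varphi(z_2)|z_1]$. Given $z_1$, we have
$$z_2=\big(-v_1/(n-1)+\sqrt{T_1}\,\tilde v,\ T_1\tilde I\big),$$
where the law of $(\tilde v,\tilde I)$ is fixed and even in $\tilde v$. So this map preserves the polynomials of degree at most $j$, for each $j$, when $I$ is given degree two.

Polynomials are dense in $L^2(\mu_n)$. Hence they are dense in the finite-dimensional fixed space, and so they exhaust it. If $\varphi$ is fixed, so is $1_{\varphi>x}$. This indicator is then a polynomial, hence constant. So $\varphi$ is constant.

Applying the gap to $\sqrt F$ and using (1), we obtain $\|\sqrt F-1\|^2\le CX$. By (2) and Jensen's inequality,
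$$\int_{F\le4}\Psi(F,1)+\int_{F>4}F+\int_{F_k>4}F_k\le CX.\tag{14}$$

*Step 3: large values.* It suffices to bound $\int_{F>4}w_kw_lF\log F$ for $k\ne l$. Put $d_k=\log(F/F_k)$. By (1) and (14), $\int_{F>4}w_kF|d_k|\le CX$. Where $F_k\le4$ or $F_l\le4$, we have $\log F\le\log4+|d_k|+|d_l|$.

Elsewhere use $Y=w_kw_lF_k^{1/p}F_l^{1/2}1_{\{F_k,F_l>4\}}$, which satisfies
$$\frac YF\ge\log\frac YF=\Big(\frac1p-\frac12\Big)\log F-\frac{d_k}p-\frac{d_l}2 .$$
By Step 1 and (14), $\int Y\le C\min(1,X)^{1/p+1/2}\le CX$. This completes the proof. ∎

## 6. An inequality uniform in $N$

**Proposition 14.** There is $C_1=C_1(\kappa)$ with the following property. Given $\delta\in(0,1)$ and $R_0,A_0\ge1$, there is $C$ such that
$$\operatorname{Ent}F\le CN\mathcal E_N(F)+180N\tau_s(f)+C_1\delta L$$
whenever $N\ge2$, $L,s\ge1$, and $F$ is a symmetric probability density with marginal $f$ satisfying
$$\tfrac12\le F\le\exp L,\qquad\int e^3f\le R_0,\qquad\int\exp(a_0(e\wedge s))f\le A_0 .$$

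*Proof.* We will choose a large integer $n_0=n_0(\delta,R_0,A_0)$. Unlabelled constants in this proof may depend on $\delta,R_0,A_0$, but not on $n_0,N,L,s$. Lemma 13 covers $N\le n_0$, so let $K=N-n_0\ge1$.

**Conditioning.** Sample $(z_1,\dots,z_N)$ from $F\sigma_N$. Let $\mathcal F_k=\sigma(z_1,\dots,z_k)$, and write $n=N-k$. For $k\le K$, define:

- $f_k$ and $g_k$, the laws of $z_{k+1}$ and $(z_{k+1},z_{k+2})$ given $\mathcal F_k$;
- $U_k$, $\bar e_k$ and $T_k$, the mean velocity, mean energy and temperature of the last $n$ particles.

By conservation and symmetry, $U_k,\bar e_k,T_k$ are $\mathcal F_k$-measurable and coincide with the corresponding quantities of $f_k$. A hat denotes normalization by $(U_k,T_k)$.

Let $F^{(k)}$ be the density, relative to $\sigma_n$, of the normalized conditional law of the last $n$ particles. It is symmetric and has marginal $\hat f_k$. It satisfies $F^{(k)}\le2\exp L$, so $\operatorname{Ent}F^{(k)}\le2L$.

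By symmetry, $\int\varphi f_k=\mathbb E[\varphi(z_N)|\mathcal F_k]$ is a martingale. Exchangeable variables with a fixed sum are nonpositively correlated, so
$$\mathbb E|U_k|^2+\mathbb E(\bar e_k-\kappa)^2\le C/n.\tag{15}$$

**Stopping.** Let $\zeta$ be the first $k\le K$ at which one of the following fails, with $\zeta=\infty$ if there is none:
$$|U_k|\le\tfrac12,\qquad|\bar e_k-\kappa|\le\tfrac12,\qquad\int e^3f_k\le\frac{R_0}\delta,\qquad\int\exp(a_0(e\wedge s))f_k\le\frac{A_0}\delta .$$
Then $\zeta\ge1$. For $n_0$ large, Doob's inequality and (15) give $\mathbb P(\zeta\le K)\le3\delta$. For $k<\zeta$ we have $T_k\in[\frac12,2]$ and $\hat e\le4e+1$.

Since $W(E/T)\le2W(E)$ for $T\ge\frac12$, homogeneity of $J$ gives
$$\mathbb E\big[1_{k<\zeta}\,\mathcal E_n(F^{(k)})\big]\le2\mathcal E_N(F).\tag{16}$$
Joint convexity of $J$ gives $\mathcal D_1(\hat g_k)\le\mathcal E_n(F^{(k)})$. Here we use that, under $\sigma_n$, the law of the other particles given a pair does not depend on the shape of that pair.

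The chain rule, stopped at $\zeta\wedge K$, reads
$$\operatorname{Ent}F=\mathbb E\sum_{k<\zeta\wedge K}\int\hat f_k\log\frac{\hat f_k}{\mu_n}+\mathbb E\operatorname{Ent}F^{(\zeta\wedge K)}.$$
By Lemma 13 and (16), the last term is at most $2C_{n_0}\mathcal E_N(F)+6\delta L$. Lemma 12(b) then gives
$$\operatorname{Ent}F\le2\,\mathbb E\sum_{k<\zeta\wedge K}H(\hat f_k)+2C_{n_0}\mathcal E_N(F)+6\delta L+CLn_0^{-1/2}.\tag{17}$$

**Applying Proposition 9.** Put $s_n=\min(s,3a_0^{-1}\log n)$. For $k<\zeta\wedge K$, apply Proposition 9 to $\hat g_k$, with cutoff $5s_n$ and
$$\theta=1,\quad a=a_0/5,\quad b=a_0/60,\quad R=260R_0/\delta,\quad A=\exp(a)A_0/\delta .$$
Its hypotheses hold because $\hat e\le4e+1$ and $\hat e\wedge5s_n\le5(e\wedge s)+1$. Moreover $\exp(5bs_n)\le n^{1/4}$ and $\tau_{5s_n}(\hat f_k)\le5\tau_{s_n}(f_k)$. By Lemma 12(a), $\log_+(\hat f_k/M)\le C_2L$ with $C_2=C_2(\kappa)$.

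If $\zeta>k+1$, then $f_{k+1}$ is $R$-regular in the coordinates of step $k$. So $\hat z_{k+1}\in\mathcal N$ forces $\zeta=k+1$. We obtain
$$H(\hat f_k)\le C\mathcal D_1(\hat g_k)+Cn^{1/4}\mathcal I(g_k)+90\tau_{s_n}(f_k)+C_2L\,\mathbb P(\zeta=k+1|\mathcal F_k).\tag{18}$$

Sum over $k<\zeta\wedge K$ and take expectations. The first term contributes at most $CN\mathcal E_N(F)$, by (16). The last contributes at most $3C_2\delta L$. For the third, the truncated exponential moment gives
$$\mathbb E\,\tau_{s_n}(f_k)=\tau_{s_n}(f)\le\tau_s(f)+Cn^{-3/2}.$$
So it contributes at most $90N\tau_s(f)+Cn_0^{-1/2}$.

**The mutual information telescopes.** Put $H_k=\mathbb EH(f_k)$. Since $\mathbb E[f_{k+1}|\mathcal F_k]=f_k$,
$$\mathbb E\,\mathcal I(g_k)=H_{k+1}-H_k\ge0 .$$
We claim that $H_k\le CLn^{-1/2}$. A change of variables gives
$$H(f_k)=H(\hat f_k)+\bar e_k-\kappa-\kappa\log T_k .$$
Lemma 12(a) gives $H(\hat f_k)\le CL/n$, and $\mathbb E\bar e_k=\kappa$. Also
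$$\log_+\frac1T\le11|T-1|+\log_+\frac1{11T}.$$
By (15), $\mathbb E|T_k-1|\le Cn^{-1/2}$. By Lemma 12(c) and $F\le\exp L$,
$$\mathbb E\log_+\frac1{11T_k}\le\int_0^\infty\min\big(1,2\exp(L-\kappa_nx)\big)\,dx\le\frac{L+2}{\kappa_n}.$$
This proves the claim.

Now telescope within each block $2^jn_0<n\le2^{j+1}n_0$:
$$\sum_{k<K}n^{1/4}(H_{k+1}-H_k)\le CL\sum_{j\ge0}(2^jn_0)^{-1/4}\le CLn_0^{-1/4}.$$
Insert these bounds in (17), and choose $n_0$ so that $Cn_0^{-1/4}\le\delta$. The proposition follows with $C_1=7+6C_2$. ∎

**Corollary 15.** For every $\delta>0$ there is $t_\delta$, independent of $N$ and $L\ge1$, such that
$$\operatorname{Ent}(P_tF)\le\delta L\qquad(t\ge t_\delta)$$
for every symmetric probability density with $\frac12\le F\le\exp L$.

*Proof.* The bounds on $F$ are preserved by $P_t$. By Lemma 12(a), Lemma 10 applies with $\eta=\min(1,CL/N)$, where $C\ge4$ depends only on $\kappa$.

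Apply Proposition 14, with parameter $\delta'$, to $P_tF$ for $t\in[1,1+k]$. Integrate in $t$ and use (13) and Lemma 10:
$$\operatorname{Ent}(P_{1+k}F)\le\big(C_{\delta',S}/k+CS^{-\gamma/2}+C_1\delta'\big)L .$$
Choose $\delta'$ small and $S$ large, and then $k$ large. ∎

## 7. Proof of Theorem 1

It remains to remove the pointwise bounds on $F$. All sets and functions below are symmetric, and all constants are independent of $N$. Write $P=P_t$, and take integrals with respect to $\sigma_N$.

For a set $A$ of measure $a\in(0,\frac12]$, put $F_A=\frac12+1_A/(2a)$. Corollary 15 with $L=2\log(1/a)$ gives, for $t\ge t_{\delta/2}$,
$$\operatorname{Ent}(PF_A)\le\delta\log(1/a).\tag{19}$$

**A uniform spectral gap.** Suppose $\langle P1_A,1_A\rangle\ge3a/4$. Then $\int_APF_A\ge\frac38+\frac a2$. The relative entropy of the Bernoulli law with this parameter, with respect to that with parameter $a$, is at least $c\log(1/a)$ on $(0,\frac12]$. This contradicts (19) when $\delta<c$.

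So at a fixed time, $\langle P1_A,1_{A^c}\rangle\ge a/4$ for all such $A$. Cheeger's inequality [LS] says that a reversible Markov operator of conductance $k$ has spectral gap at least $k^2/8$. Since $P$ is positive semidefinite, there is $c>0$ with
$$\operatorname{Var}(P_t\varphi)\le\exp(-ct)\operatorname{Var}\varphi .\tag{20}$$

**Splitting the density.** Let $\Theta(x)=|x|\log(1+|x|)$. Then
$$\Psi(1+x,1)\le2\Theta(x),\qquad\Theta(x)\le x^2,\qquad\Theta(x+x')\le2\Theta(x)+2\Theta(x').$$
Fix $K\ge3$ and a density $F$ with finite entropy. Put $G=(F-K)_+$ and $m=\int G\le1$. Let $A_r=\{F>r\}$ and $a_r=\sigma_N(A_r)\le1/r$. Since $\Psi(x,1)=\int_1^x\log r\,dr$,
$$m\log K\le\int_K^\infty a_r\log r\,dr\le\operatorname{Ent}F.\tag{21}$$
We have
$$\operatorname{Ent}(PF)\le4\|P(F\wedge K-1)\|^2+4\int\Theta(PG).$$
The function $F\wedge K-1$ has mean $-m$. By (20) and (21),
$$\|P(F\wedge K-1)\|^2\le\Big(\frac1{\log K}+C_K\exp(-ct)\Big)\operatorname{Ent}F.\tag{22}$$

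**The unbounded part.** Assume $m>0$, and put $\varphi=\log(1+PG)$. Then
$$\int\Theta(PG)=\int_K^\infty\langle P1_{A_r},\varphi\rangle\,dr .$$
Fix $\varepsilon\in(0,1)$ and let $B_r=\{PG>r^\varepsilon\}$. For $r\ge K$,
$$\varphi\le\Big(\varepsilon+\frac1{\log K}\Big)\log r+(\varphi-\log r)_++1_{B_r}\log r .$$
The first term is controlled by (21). The second contributes at most $m$, because $P1_{A_r}\le1$ and $\int_1^\infty(\varphi-\log r)_+dr\le PG$.

For the third, note that $\sigma_N(B_r)\le b_r:=mr^{-\varepsilon}$. If $a_r\le mr^{-2}$, use $\langle P1_{A_r},1_{B_r}\rangle\le mr^{-2}$. These values of $r$ contribute at most $m$.

Otherwise $\log(1/a_r)\le(2/\varepsilon)\log(1/b_r)$. Apply (3) with the test function $1_{B_r}\log(1/b_r)$, and then (19):
$$\langle P1_{A_r},1_{B_r}\rangle\le2a_r\int_{B_r}PF_{A_r}\le2a_r\,\frac{\delta\log(1/a_r)+1}{\log(1/b_r)}\le a_r\Big(\frac{4\delta}\varepsilon+\frac2{\varepsilon\log K}\Big).$$
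Using (21) again, we conclude that
$$\int\Theta(PG)\le\Big(\varepsilon+\frac{4\delta}\varepsilon+\frac5{\varepsilon\log K}\Big)\operatorname{Ent}F.\tag{23}$$

Choose $\varepsilon$ small, then $K$ large and $\delta$ small, and finally $t=t_*$ large. By (22) and (23),
$$\operatorname{Ent}(P_{t_*}F)\le\tfrac12\operatorname{Ent}F$$
for every $N$ and every symmetric $F$. Iteration and monotonicity of entropy prove Theorem 1 with $\lambda=(\log2)/t_*$. ∎
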